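\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square,authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Es}{\mathbb{E}^s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\title{Energy Drift of Hamilton-Pontryagin Integrators:\\
The Exponential Time Scale Is Sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A variational integrator with step size $h$ nearly conserves the energy of an analytic mechanical system for $e^{c/h}$ steps. This paper proves that this time scale is sharp for the St\"ormer-Verlet method on tori, on compact Lie groups, and on general compact manifolds. For almost every analytic potential and every sufficiently small $h$, any given interval of energies that carries a transverse homoclinic orbit is crossed by a numerical trajectory within $e^{C/h}$ steps.

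If the exact flow is Anosov at these energies, then drift is the typical behavior. Almost every numerical trajectory leaves the interval, and all but an exponentially small fraction leave it within $e^{C/h}$ steps.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Overview.} This paper determines how long a variational integrator retains the energy of a chaotic mechanical system. On a flat space the integrator is the St\"ormer-Verlet method,
\[
q_{k+1}-2q_k+q_{k-1}=-h^2\nabla V(q_k).
\]
On a Lie group it is the generalization that \cite{BM} derived from the Hamilton-Pontryagin (HP) principle. Write $\Phi_h$ for one step of the method and $H$ for the energy. If $V$ is analytic, backward error analysis gives
\begin{equation}\label{eq:bea}
|H(\Phi_h^k\zeta)-H(\zeta)|\le Ch^2,\qquad 0\le k\le e^{c/h},
\end{equation}
uniformly for initial data $\zeta$ of bounded energy. This estimate is the main theoretical reason for trusting such methods in long simulations. It does not say whether the restriction on $k$ belongs to the method or only to the proof.

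We show that it belongs to the method. Fix almost any analytic potential and an energy interval on which the exact flow has a horseshoe. Then for \emph{every} small $h$ some numerical trajectory crosses that interval in $e^{C/h}$ steps (Theorem~\ref{thm:A}). If the flow is Anosov there, a randomly chosen numerical trajectory leaves the interval after a number of steps between $e^{c/h}$ and $e^{C/h}$, with probability $1-O(h^2)$ (Theorem~\ref{thm:B}).

The difficulty is that the drift is invisible at every order in $h$. The proof never computes it. Instead it considers a cylinder of hyperbolic periodic orbits, and the maps $G_j$ of this cylinder obtained by going around quadrilaterals with stable and unstable sides. The key step is an approximate identity on the cylinder, valid for any vector field $Y$:
\[
\Div Y=\underbrace{\sum\nolimits_j (u_j\circ G_j-u_j)}_{\text{removed by time averaging}}+\underbrace{O(e^{-2/h})}_{\text{remainder}},\qquad \|u_j\|_{C^1}\le e^{C/h}.
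\]
To obtain it, the quadrilaterals are made so thin that the $G_j$ behave like vector fields. These fields can be steered independently by adding to $V$ a polynomial of degree $O(1/h)$. The cost of steering is $e^{O(1/h)}$, \emph{however thin the quadrilaterals are}. A Borel-Cantelli argument then shows that for almost every $V$ the fields span the tangent plane, at all points and for all small $h$.

Finally, take $\Div Y$ to be the difference of two probability densities located at different energies. The identity implies that their time averages nearly coincide, and this forces transport of energy.

\section{Background and Setting}

This section recalls the earlier work closest to ours and the ideas borrowed from it.

\paragraph{Variational Integrators.} Integrators derived from a discrete action are symplectic and conserve momentum maps \citep{MW}. \cite{BM} construct such methods on Lie groups. They motivate them by their energy behavior and by their observed accuracy for long-time statistics, such as the temperatures computed by \cite{LMOW}. Estimate \eqref{eq:bea} goes back to \cite{Ne}, \cite{BG}, \cite{HL} and \cite{Re}; see \citet[Chapter IX]{HLW}, and \cite{Ha} for manifolds. \cite{Re} and \cite{Tu} justify computed averages over long but finite times.

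On longer time scales, \cite{Sh} shows that for nondegenerate integrable systems most trajectories lie on invariant tori, so that their energy error stays small forever. In the other direction, \cite{GM} show that a symplectic method cannot in general conserve the energy exactly, and \cite{FS} study the exponentially small splitting of separatrices caused by discretization. Neither result produces an energy error that stays large as $h\to0$. We know of no earlier proof of such an error for the St\"ormer-Verlet method, applied at bounded energy to a fixed analytic system with finitely many degrees of freedom.

\paragraph{Arnold Diffusion.} Energy drift near a horseshoe is an instance of a priori chaotic Arnold diffusion. Its geometric theory rests on iterated function systems \citep{Mo} and scattering maps \citep{DLS}. The closest result to Theorem~\ref{thm:A} is that of \cite{GT}, who obtain drifting orbits for a generic analytic perturbation of a symplectic map with a homoclinic channel and a twist condition. They perturb the map itself, and give no time estimate. Here the map is dictated by the numerical method, only the potential may be varied, and one potential must serve for all small $h$.

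Time estimates and stochastic limits are known when the leading term of the perturbation can be computed; see \cite{KZZ} and \cite{CG}. The former also use a Bernoulli measure on an invariant lamination, much as in \S\ref{sec:transport}. Specially constructed analytic examples with nearly optimal Nekhoroshev times are given by \cite{Zh}. None of these results concerns Lebesgue almost every initial condition.

\paragraph{Partial Hyperbolicity and Prevalence.} Moving in a neutral direction by stable-unstable quadrilaterals is an idea of \cite{Br}, connected with cohomological equations by \cite{KK}. Our averaging lemma is a quantitative form of Hopf's argument, and the tubes in \S\ref{sec:transport} are relatives of the juliennes used by \cite{BW}. The notion of ``almost every'' follows \cite{HSY}. Interpolation polynomials along orbits were combined with the Borel-Cantelli lemma by \cite{KH}.

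\paragraph{Organization of the Paper.} In \S\ref{sec:results} the method is defined and the two theorems are stated. In \S\ref{sec:hyp} the hyperbolic structure of the discrete flow is described. In \S\ref{sec:loops} the identity for $\Div Y$ is established. In \S\ref{sec:transport} the theorems are deduced from it.

\section{Variational Integrators and Energy Drift}\label{sec:results}

This section fixes the integrator and the class of potentials, and states the results.

\paragraph{The St\"ormer-Verlet Method.} Let $Q$ be a compact connected real-analytic Riemannian manifold of dimension $d\ge2$. Let $H(q,p)=\frac12|p|^2+V(q)$ on $T^*Q$, with flow $\phi^t$ and symplectic form $\omega$. Let $\Delta(q_0,q_1)$ be a symmetric function, analytic near the diagonal, with $\Delta=\operatorname{dist}^2+O(\operatorname{dist}^3)$.

\begin{definition}
The \textbf{St\"ormer-Verlet map} $\Phi_h(q_0,p_0)=(q_1,p_1)$ is given by $p_0=-D_1L_h$ and $p_1=D_2L_h$, where
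\[
L_h(q_0,q_1)=\frac{\Delta(q_0,q_1)}{2h}-\frac h2\big(V(q_0)+V(q_1)\big).
\]
\end{definition}

On compact sets $\Phi_h$ depends analytically on $h$ up to $h=0$. It is symplectic, of order two, and reversed by $p\mapsto-p$. It consists of a half kick $p\mapsto p-\frac h2dV(q)$, a map independent of $V$, and another half kick.

On a flat torus, $\Delta=|q_1-q_0|^2$ gives the classical method. On a Lie group with a left-invariant metric take $\Delta=|\tau^{-1}(g_0^{-1}g_1)|^2$, where $\tau$ is the exponential map, the Cayley map, or any analytic chart with $D\tau(0)=\mathrm{id}$ and $\tau(v)\tau(-v)=e$. This gives the HP St\"ormer-Verlet method of \cite{BM}, written in canonical momenta.

\paragraph{Almost Every Potential.} Embed $Q$ analytically in the unit ball of some $\R^m$. Fix any analytic function $V_*$ on $Q$ and any numbers $\delta>0$ and $0<\rho<1$. Set
\begin{equation}\label{eq:random}
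V(q)=V_*(q)+\delta\sum_{\alpha\in\mathbb N^m}\xi_\alpha\,\rho^{|\alpha|}q^\alpha,
\end{equation}
where the $\xi_\alpha$ are independent and uniform in $[-1,1]$. Every such $V$ is analytic. The phrase \emph{almost every $V$} refers to this probability measure.

\begin{definition}
Let $I=[E_-,E_+]$, with $E_-<E_+$, consist of regular values of $H$. It is a \textbf{chaotic range} if each level $H=E\in I$ contains a hyperbolic periodic orbit $\gamma_E$ and an orbit homoclinic to it, transverse within the level, both depending continuously on $E$. It is an \textbf{Anosov range} if each of these levels is connected and the flow on it is Anosov.
\end{definition}

Both properties persist when $I$ is slightly enlarged or $V$ is slightly changed. An Anosov range is a chaotic range, by structural stability. A single transverse homoclinic orbit on a regular level gives a chaotic range; standard examples are in \cite{HM}. If $Q$ has negative curvature, every compact interval of sufficiently high energies is an Anosov range.

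\begin{theorem}\label{thm:A}
For almost every $V$ and every chaotic range $[E_-,E_+]$ of $V$, there are $C,h_0>0$ with the following property. For every $0<h<h_0$ there are $\zeta\in T^*Q$ and $0<k\le e^{C/h}$ such that
\[
H(\zeta)<E_-,\qquad H(\Phi_h^k\zeta)>E_+.
\]
\end{theorem}

For an interval $I$, let $T_h(\zeta)$ be the least $k\ge0$ with $H(\Phi_h^k\zeta)\notin I$, and $\infty$ if there is none. Volume means Liouville volume.

\begin{theorem}\label{thm:B}
For almost every $V$ and every Anosov range $I$ of $V$, there are $C,h_0>0$ with the following property. For every $0<h<h_0$ the exit time $T_h$ is finite almost everywhere, and
\[
\operatorname{vol}\{\zeta\in H^{-1}(I):T_h(\zeta)>e^{C/h}\}\le e^{-1/h}.
\]
Hence, by \eqref{eq:bea}, a uniformly distributed $\zeta\in H^{-1}(I)$ satisfies $c\le h\log T_h(\zeta)\le C$ with probability $1-O(h^2)$.
\end{theorem}

\paragraph{Remarks.} (a) By Theorem~\ref{thm:A}, no function uniformly close to $H$ is exactly conserved by $\Phi_h$, whatever its regularity.

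(b) After the exit in Theorem~\ref{thm:B}, the energy stays within $O(h^2)$ of $\partial I$ for another $e^{c/h}$ steps. The mean kinetic energy over that stretch therefore differs from that of the exact solution by at least
\[
\operatorname{dist}(H(\zeta),\partial I)-(\max V-\min V)-O(h^2).
\]
In negative curvature this can be made arbitrarily large by choosing $I$ long. So the computed temperature is eventually wrong for typical data.

(c) For these Lagrangians the variational Euler methods of \cite{BM} are conjugate to $\Phi_h$ by a half kick, which changes $H$ by $O(h)$. Both theorems hold for them, with $O(h)$ in place of $O(h^2)$.

\section{Hyperbolic Structure of the Discrete Flow}\label{sec:hyp}

This section selects suitable homoclinic orbits of the exact flow, and then records what normal hyperbolicity says about the discrete flow.

\paragraph{Homoclinic Orbits.} By the Smale-Birkhoff theorem, over a chaotic range the orbits $\gamma_E$ lie in a continuous family of \emph{horseshoes}. These are locally maximal hyperbolic sets on which the flow is a suspension of one and the same transitive subshift of finite type, of positive entropy.

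\begin{lemma}\label{lem:balls}
Let $\gamma$ be a periodic orbit in a horseshoe, and let $\Gamma_0$ be an orbit of the horseshoe homoclinic to $\gamma$. There are further such orbits $\Gamma_1,\dots,\Gamma_5$ and closed balls $B_1,\dots,B_5\subset\R^m$ with the following property. The part of $\gamma\cup\Gamma_0\cup\dots\cup\Gamma_5$ lying over $B_i$ is a single arc of $\Gamma_i$. This arc passes over the center of $B_i$, and some linear function on $\R^m$ has positive time derivative along it.
\end{lemma}

\begin{proof}
Consider homoclinic orbits that follow $\Gamma_0$ three times, with two long pauses near $\gamma$, the second much longer than the first. The time reverse of such an orbit is either not homoclinic to $\gamma$, or has its pauses in the other order. So we can choose five of them, different from $\Gamma_0$, none of which is the reverse of any of $\Gamma_0,\dots,\Gamma_5$. In particular $p\ne0$ along them.

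At a given energy, an orbit is determined up to reversal by one point of its projection to $Q$ and the tangent line there. Hence every crossing of the projection of $\Gamma_i$ with itself, or with that of another orbit in the list, has distinct tangent lines. Such crossings are finite in number on compact time intervals. Choose a compact arc of $\Gamma_i$ whose projection misses that of $\gamma$. Only compact parts of the homoclinic orbits project near this arc, so it contains a point that is not a crossing. A small ball about this point will do.
\end{proof}

\begin{definition}
Let $\lambda$ be the least positive Lyapunov exponent of $\gamma$, and let $W^{uu}(\gamma)$ be the strong unstable manifold belonging to the exponents larger than $\lambda$. A homoclinic orbit is \textbf{slow} if it does not lie in $W^{uu}(\gamma)$.
\end{definition}

When $d=2$ every homoclinic orbit is slow. In general we have the following.

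\begin{lemma}\label{lem:slow}
For almost every $V$, every periodic orbit in every horseshoe has a slow homoclinic orbit in that horseshoe.
\end{lemma}

\begin{proof}
Suppose that this fails at some $(\xi,E)$, and take $\Gamma_1,\Gamma_2$ from Lemma~\ref{lem:balls}. Continue $\gamma,\Gamma_1,\Gamma_2$ to nearby $(\xi,E)$, and continue $W^{uu}(\gamma)$ with its dimension fixed. By separability, countably many such local families account for all failures. In one family, the inclusion $\Gamma_i\subset W^{uu}(\gamma)$ implies a scalar $C^1$ equation $e_i(\xi,E)=0$. Here $e_i$ is a coordinate of $\Gamma_i$ in $W^u_{\rm loc}(\gamma)$, normal to $W^{uu}(\gamma)$.

Add to $V$ a smooth function supported in $B_i$ and vanishing on the projected arc. Along the arc its differential is an arbitrary compactly supported conormal force. Conormal kicks at two nearby times span the tangent space of the energy level modulo the flow direction. By transversality, $\Gamma_i$ can therefore be moved to first order in any direction of $W^u_{\rm loc}(\gamma)$ modulo the flow. Meanwhile $\gamma$, its local invariant manifolds and the other homoclinic orbit stay fixed.

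Polynomials are dense in $C^\infty(Q)$, so $(e_1,e_2)$ has rank two with respect to two of the coefficients $\xi_\alpha$. Fix the other coefficients. Locally the zero set is a $C^1$ curve in the space of these two coefficients and $E$. Its projection to the plane of the coefficients is null, and Fubini's theorem finishes the proof.
\end{proof}

\paragraph{Localization.} It suffices to prove the theorems for each interval $I$ with rational endpoints. Let $V_0$ be a potential of the form \eqref{eq:random} that satisfies Lemma~\ref{lem:slow}, and for which $I$ is a chaotic, respectively Anosov, range. By the Lindel\"of property it suffices to prove the conclusions for almost every $\xi$ in some product neighborhood of the coefficients of $V_0$. Such neighborhoods can be taken small in any $C^R$ norm.

Choose compact intervals $I\Subset I'\Subset J$ that are ranges of the same kind for $V_0$. Let $\Lambda_0$ be the union of the horseshoes of $V_0$ over $J$. Let $A_0$ and $A'$ be the annuli formed by the orbits $\gamma_E$ with $E\in J$ and $E\in I'$ respectively.

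\paragraph{The Cut-Off Map.} By the Hamilton-Jacobi equation, $s\mapsto\Phi_s$ is the flow of the time-dependent Hamiltonian $\mathcal E_s=-\partial_sL_s$, regarded as a function of $(q_1,p_1)$. Since the method has order two, $\mathcal E_s=H+O(s^2)$. Given a smooth function $\beta$ supported in the interior of $J$, let $\tilde\Phi_h$ be the time-$h$ map of
\[
H+\beta(H)(\mathcal E_s-H).
\]
This map is symplectic and changes $H$ by $O(h^3)$. It equals $\Phi_h$ at energies near which $\beta=1$, and it conserves $H$ at energies outside $\operatorname{supp}\beta$. Its value at $(q,p)$ depends on $V$ only within distance $O(h)$ of $q$.

Write $h=\theta/N$ with $N=\lceil1/h\rceil$, and put
\[
F=\tilde\Phi_{\theta/N}^{\,N}.
\]
From now on $\theta$ and $N$ are treated as independent. The usual convergence estimate gives $F=\phi^\theta+O(N^{-2})$, together with any fixed number of derivatives in the initial point, in $\theta$ and in $V$.

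Call $(V,\theta,N)$ \emph{admissible} if $V$ is close enough to $V_0$ in a high enough norm $C^{R'}$, $\theta$ is close enough to $1$, and $N$ is large enough. Here $V$ need only be smooth. The thresholds will be tightened finitely many times. Constants $c,C>0$ are independent of admissible data, and of the integers $L$ and $n$ introduced below.

\paragraph{Normal Hyperbolicity.} The set $\Lambda_0$ is laminated by surfaces, each swept out by one orbit as $E$ varies. The derivative of the flow along a leaf preserves the Hamiltonian vector field and $dH$, so it grows at most linearly. Thus the lamination is normally hyperbolic and center bunched to every order. It is plaque expansive, because its leaves are distinguished by their itineraries.

Near the boundary $F$ preserves $H$. So $F$ extends to a closed manifold by closing up the energy parameter into a circle, and the extension plays no further role. Parameters are treated as additional neutral variables. The following are then standard consequences of \cite{HPS}, \cite{Fe} and \cite{PSW}; see \cite{Wi} for $C^R$ holonomies, and \cite{PS} and \cite{BP} for (H4). Given $\eta>0$ and $R\ge5$, they hold for admissible data, and all the objects are close to those of the exact flow of $V_0$.

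\begin{description}
\item[(H1)] $F$ has an invariant set $\Lambda$ laminated by invariant surfaces, with the same itineraries as $\Lambda_0$. There is a H\"older invariant splitting $E^s\oplus E^c\oplus E^u$ over $\Lambda$, with $E^c$ tangent to the leaves. The bundles $E^s$ and $E^u$ are exponentially contracted and expanded, and $\|DF^k|E^c\|\le Ce^{\eta|k|}$. The hyperbolic rates and H\"older exponents do not deteriorate as $\eta\to0$. The continuation of $A_0$ is an annulus $A$, which we identify with $A_0$ by a fixed tubular projection. Put $f=F|A$.

\item[(H2)] A disc in $A$ has a neighborhood in $\Lambda$, called a \emph{box}, which is a union of plaques $P_{ab}$ indexed by a past itinerary $a$ and a future itinerary $b$. The itineraries of $A$ are denoted by $0$. Local strong stable leaves define holonomies $P_{ab}\to P_{a'b}$, and local strong unstable leaves define holonomies $P_{ab}\to P_{ab'}$. Plaques and holonomies are uniformly $C^R$, jointly in the point, in $\theta$, and in $V$ along affine subspaces of $C^{R'}$ of bounded dimension.

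These objects are limits of exponentially convergent graph transforms. Hence they change by $O(e^{-cL})$ if the itineraries are changed beyond the $L$-th symbol, or if $F$ is changed in a region that the orbits concerned do not approach within $L$ iterates.

\item[(H3)] Near $A$ there are uniformly $C^3$ coordinates $(z,x,y)\in A\times\R^{d-1}\times\R^{d-1}$. The local stable and unstable manifolds of $A$ are $\{x=0\}$ and $\{y=0\}$, and the strong leaves in them are given by $z=\text{const}$. Moreover,
\begin{equation}\label{eq:nf}
F(z,x,y)=\big(f(z)+O(|x||y|),\;M^u(z,x,y)\,x,\;M^s(z,x,y)\,y\big).
\end{equation}
If a normal bundle is not orientable, $x$ or $y$ is defined up to a reflection, which will not matter.

\item[(H4)] In the Anosov case, the splitting, the bounds in (H1) and the strong foliations extend to all of $H^{-1}(J)$. The foliations are absolutely continuous, with uniformly bounded Jacobians. Between two transversals at $C^1$ distance $t$, the holonomy has Jacobian $1+O(t^c)$.
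\end{description}

Since $F$ preserves $\omega$, the rates in (H1) show that $E^s$ is the kernel of $\omega$ on $E^s\oplus E^c$, and $E^u$ is its kernel on $E^c\oplus E^u$. So $\omega$ defines an \emph{area} on each leaf. The holonomies slide along the kernel of a closed form, and therefore preserve this area.

\section{Holonomy Loops}\label{sec:loops}

The aim of this section is the identity for $\Div Y$ announced in the overview.

\begin{definition}
The \textbf{loop} of a past $a$ and a future $b$ is the composition of holonomies
\[
G:\;P_{00}\xrightarrow{\;s\;}P_{a0}\xrightarrow{\;u\;}P_{ab}\xrightarrow{\;s\;}P_{0b}\xrightarrow{\;u\;}P_{00}.
\]
It is an area-preserving local diffeomorphism of $A$. It has \textbf{length} at most $l$ if $a$ and $b$ follow the periodic itinerary of $A$ beyond their $l$-th symbols.
\end{definition}

\paragraph{Steering Thin Loops.} The essential point of the next proposition is that $K_1$ does not depend on $K$.

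\begin{proposition}\label{prop:steer}
Let $z_0\in A'$ lie on $\gamma_{E_0}$. There is $K_1$ such that for every integer $K\ge K_1$ there are a disc $D\ni z_0$ and a cut-off $\beta_0$, equal to $1$ near $E_0$, with the following property. For admissible data, the map $F$ built from $\beta_0$ has loops $G_1,\dots,G_5$ of length $O(KN)$, whose itineraries depend only on $K$ and $N$. In a fixed chart on $D$ put
\[
\eps=e^{-KN},\qquad X_i=(G_i-\mathrm{id})/\eps,\qquad X=(X_1,\dots,X_5).
\]
\begin{enumerate}
\item[(a)] The derivatives of $X_i$ of order at most two in $(z,\theta,V)$ are bounded by $e^N$, where $V$ is measured in $C^{R'}$.
\item[(b)] For each $z\in D$ and each unit vector $v\in(\R^2)^5$ there is a polynomial $w$ with $|D_VX(z)\cdot w-v|\le\frac12$. Its degree is at most $K_1N$, and the absolute values of its coefficients sum to at most $e^{K_1N}$.
\end{enumerate}
\end{proposition}

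\begin{proof}
In this proof the constants $c,C$ that occur in exponents and degrees are independent of $K$. Constant prefactors may depend on $K$, and are absorbed by taking $N$ large.

Let $\gamma=\gamma_{E_0}$ have period $t_0$ and least positive exponent $\lambda$. Let $\Gamma_0$ be a slow homoclinic orbit, and take $\Gamma_i$ and $B_i$ from Lemma~\ref{lem:balls}. Fix a box at $z_0$ that is much thinner than the distance from the balls to the projection of $\gamma\cup\Gamma_0$. Let $a_i$ be the past of a point of $\Gamma_i\cap W^s_{\rm loc}(\gamma)$ in this box. Let $b$ be the future that makes $\lfloor KN/(\lambda t_0)\rfloor$ turns along $\gamma$, follows $\Gamma_0$ once, and then stays along $\gamma$. Let $G_i$ be the loop of $a_i$ and $b$.

Take $\beta_0$ supported in a short interval about $E_0$. The orbits considered below have their energy in this interval for all time, so they stay as close as we like to $\gamma\cup\Gamma_0\cup\Gamma_i$.

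\smallskip
\emph{Step 1: the size of a loop.} Let $\zeta_1,\zeta_2,\zeta_3$ be the successive images of $z\in D$ around the loop. In the coordinates (H3),
\[
\zeta_1=(z,0,*),\qquad \zeta_3=(G_i(z),*,0).
\]
The orbits of $\zeta_2$ and $\zeta_3$ stay near $A$ for $M$ iterates and then leave along $\Gamma_0$. For admissible data $|\lambda M-KN|\le N/10$. Choose $\eta$ so small that $4\eta M\le N/10$.

The exponents of $\gamma$ are symmetric about zero, because the flow is Hamiltonian. So \eqref{eq:nf} gives
\begin{equation}\label{eq:xy}
|x(F^k\zeta_2)|\le Ce^{-(\lambda-\eta)(M-k)},\qquad |y(F^k\zeta_2)|\le Ce^{-(\lambda-\eta)k},\qquad 0\le k\le M.
\end{equation}
Since $\Gamma_0$ is slow, its $x$-coordinate enters in backward time any narrow cone about the Floquet subspace of exponent $\lambda$. Near $\gamma$ such a cone is invariant under $(M^u)^{-1}$, which multiplies lengths in it by at least $e^{-\lambda-\eta}$ in an adapted norm. Hence $|x(\zeta_2)|\ge ce^{-(\lambda+\eta)M}$. The unstable leaf of $\zeta_1$ is uniformly transverse to $\{x=0\}$, so $|\zeta_2-\zeta_1|$ is comparable to $|x(\zeta_2)|$.

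By \eqref{eq:nf} and \eqref{eq:xy},
\[
z(F^M\zeta_2)=f^M(z(\zeta_2))+O\big(Me^{-(\lambda-2\eta)M}\big),\qquad z(F^M\zeta_3)=f^M(G_i(z)).
\]
The points $F^M\zeta_2$ and $F^M\zeta_3$ lie on one stable leaf, so their distance is $O(|y(F^M\zeta_2)|)$. Applying $f^{-M}$ gives $|G_i(z)-z(\zeta_2)|\le CMe^{-(\lambda-3\eta)M}$. Altogether,
\begin{equation}\label{eq:size}
e^{-N/2}\eps\le|\zeta_2-\zeta_1|\le e^{N/2}\eps,\qquad |G_i(z)-z|\le e^{N/2}\eps.
\end{equation}
By (H2) with $R=8K$, the map $G_i-\mathrm{id}$ is bounded in $C^R$ as a function of $(z,\theta,V)$. Interpolation between $C^0$ and $C^R$ bounds its $C^2$ norm by $C(e^{N/2}\eps)^{1-2/R}\le e^N\eps$. This proves (a).

\smallskip
\emph{Step 2: a polynomial that acts at one step.} Let $q_k$ and $\hat q_k$ be the positions of $\tilde\Phi_h^k\zeta_1$ and $\tilde\Phi_h^k\zeta_2$. Write $B_i=B(q_*,3r)$, and let $\ell$ be the linear function of Lemma~\ref{lem:balls}. Every $k$ for which $q_k$ or $\hat q_k$ lies in $B(q_*,2r)$ belongs to an interval $\mathcal K\subset[-CN,0]$ on which $\ell(q_{k+1})-\ell(q_k)\ge c/N$. These two constants are independent of $K$.

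Take $j\in\mathcal K$ with $|q_j-q_*|<r/2$, and a symmetric $m\times m$ matrix $W$ with $\|W\|\le e^N$. For an integer $K_0$ define
\begin{equation}\label{eq:w}
w(q)=\tfrac12\langle W(q-q_j),q-q_j\rangle\prod_{k\in\mathcal K\setminus\{j\}}\left(\frac{\ell(q)-\ell(q_k)}{\ell(q_j)-\ell(q_k)}\right)^{3}\left(1-\frac{|q-q_j|^2}{4}\right)^{K_0N},
\end{equation}
where the last factor stands outside the product. Since $l!\,(c/N)^l\ge e^{-N/c}$ for all $l$, the product has coefficient sum at most $e^{CN}$. On $Q\setminus B(q_*,r)$ the base of the last factor lies in $[0,1-r^2/16]$. So we can fix $K_0$, independently of $K$ and $R'$, such that $w$ has $C^{R'}$ norm at most $e^{-3N}$ on that set for large $N$. Then $w$ has degree at most $CN$. Its coefficient sum, and its $C^3$ norm on the unit ball, are at most $e^{CN}$.

Let $w'$ be the product of $w$ with a fixed smooth function that is supported in $B(q_*,2r)$ and equals $1$ on $B(q_*,r)$. By (a),
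\begin{equation}\label{eq:far}
|D_VX\cdot(w-w')|\le e^{-N}.
\end{equation}
By construction $dw'(q_k)=0$ for all $k\in\mathbb Z$, and the Hessian of $w'$ vanishes at $q_k$ for $k\ne j$. With \eqref{eq:size} this gives
\begin{equation}\label{eq:kick}
dw'(\hat q_j)=W(\hat q_j-q_j)+O(e^{CN}\eps^2),\qquad dw'(\hat q_k)=O(e^{CN}\eps^2)\quad(k\in\mathcal K\setminus\{j\}),
\end{equation}
where vectors of $\R^m$ are regarded as covectors on $Q$.

\smallskip
\emph{Step 3: the response of the loops.} Replace $V$ by $V+tw'$ with $t$ small. The orbits that define $G_l(z)$ for $l\ne i$ never pass over $B_i$, so these loops do not change. For the same reason $P_{0b}$, its local stable leaves, and the last two holonomies of $G_i$ do not change.

The orbit of $\zeta_1$ does not change either, because $dw'(q_k)=0$. Before the visit to $B_i$, its local unstable leaves are also unchanged. During the visit the energy is near $E_0$, so that $\tilde\Phi_h=\Phi_h$, and the perturbation adds the kick $-th\,dw'$ at each step point. Thus $\zeta_2$ moves, modulo $E^u$, with velocity
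\[
\dot\zeta=\sum_{k\in\mathcal K}D\Phi_h^{-k}\cdot\big(0,-h\,dw'(\hat q_k)\big).
\]
It remains in the unchanged center-stable manifold of $P_{0b}$. Therefore $D_VG_i(z)\cdot w'=\Pi\dot\zeta$, where $\Pi$ is the projection to $E^c$ along $E^s\oplus E^u$, followed by the derivative of the last two holonomies. The map $\Pi$ is bounded and has a bounded right inverse.

It remains to prescribe $\dot\zeta$. In a chart with metric tensor $\mathsf g$, the position after $l\in\{1,2\}$ steps is
\begin{equation}\label{eq:twist}
q+lh\,\mathsf g^{-1}(q)\,p+O(h^2)\quad\text{in }C^1.
\end{equation}
During the visit, the phase-space distance between the two orbits is comparable to $|\zeta_2-\zeta_1|$. By \eqref{eq:twist}, for small $c$, at most one of any three consecutive indices can satisfy $|\hat q_k-q_k|<ch|\zeta_2-\zeta_1|$. So there are $j<j'\le j+2$, with $q_j,q_{j'}\in B(q_*,r/2)$, at both of which $|\hat q_k-q_k|\ge che^{-N/2}\eps$.

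By \eqref{eq:twist} again, any tangent vector of size $O(\eps)$ is produced by kicks of size $O(N\eps)$ at the steps $j$ and $j'$. By \eqref{eq:kick}, two polynomials \eqref{eq:w} with $\|W\|\le CN^3e^{N/2}\le e^N$ realize these kicks, with a total error $O(e^{CN}\eps^2)$.

Do this for $i=1,\dots,5$ and add the ten polynomials. By \eqref{eq:far} their sum satisfies
\[
D_VX(z)\cdot w=v+O(e^{-N}+e^{CN}\eps).
\]
This proves (b) once $K_1$ exceeds the constants $C$ in the exponents and degrees above.
\end{proof}

\paragraph{The Loop Identity.} From now on $F$ is built from a fixed cut-off $\beta$ that equals $1$ near $I'$. The divergence on $A$ is taken with respect to area.

\begin{theorem}\label{thm:loops}
For almost every $V$ near $V_0$ there is $N_0$ with the following property. For all $N\ge N_0$ and all admissible $\theta$ there are boundedly many loops $G_j$ of length at most $CN$, defined on discs covering $A'$, such that:
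\begin{enumerate}
\item[(i)] Every $C^2$ vector field $Y$ supported in $A'$ satisfies
\[
\Div Y=\sum_j(u_j\circ G_j-u_j)+\mathcal R,\qquad \|u_j\|_{C^1}\le e^{CN}\|Y\|_{C^2},\quad \|\mathcal R\|_\infty\le Ce^{-2N}\|Y\|_{C^2}.
\]
Here $u_j$ is supported in $\operatorname{supp}Y$, and in a fixed compact part of the disc of $G_j$.
\item[(ii)] For every $z\in A'$, one of the maps $G_j^{\pm1}$ is defined near $z$ and strictly increases $H$ at $z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $z_0\in A'$ and apply Proposition~\ref{prop:steer}, with $K$ to be chosen. Until it is chosen, constants in exponents are independent of $K$. Regard $X(z)$ as a $2\times5$ matrix.

Fix $(z,\theta,N)$. Consider $X(z)\in\R^{10}$ as a function of the coefficients $\xi_\alpha$ with $|\alpha|\le K_1N$, whose number is polynomial in $N$. By (b) and \eqref{eq:random}, its differential is everywhere onto, with least singular value at least $e^{-CN}$. By (a) and the Cauchy-Binet formula, at each $\xi$ the same is true, with a larger $C$, of the differential with respect to some ten of these coefficients.

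Fix a set of ten coefficients, and the values of all the others. Consider the points of this ten-dimensional slice at which the last bound holds. By Taylor's formula and (a), two such points with the same image are at least $e^{-CN}$ apart. So $X(z)$ is at most $e^{CN}$-to-one on them. The area formula, Fubini's theorem and a sum over the sets of ten now give
\[
\mathbb P\{X(z)\in\mathcal Z\}\le e^{CN}\operatorname{Leb}(\mathcal Z)\qquad\text{for Borel }\mathcal Z\subset\R^{10}.
\]
Here and below events are restricted to a product neighborhood on which $V$ is admissible.

Let $\mathcal Z$ consist of the matrices with columns of length at most $e^N$ and least singular value at most $2\kappa$. For each of them there is a unit vector, among $O(e^N/\kappa)$ fixed ones, whose inner product with all five columns is at most $3\kappa$ in absolute value. Hence $\operatorname{Leb}(\mathcal Z)\le Ce^{6N}\kappa^4$.

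By (a), a net of $O(e^{3N}\kappa^{-3})$ points $(z,\theta)$ determines $X$ to within $\kappa$. So the probability that $X$ has least singular value at most $\kappa$ for \emph{some} $(z,\theta)$ is at most $e^{CN}\kappa$. Take $\kappa=e^{-K_2N}$ with $K_2=C+1$. By the Borel-Cantelli lemma, for almost every $V$ and all large $N$,
\begin{equation}\label{eq:span}
\text{the least singular value of }X(z)\text{ is at least }e^{-K_2N}\text{ for all }z\in D\text{ and all }\theta.
\end{equation}

Next we pass from $\beta_0$ to $\beta$. The two maps $F$ agree near the level $E_0$, and one iterate changes $H$ by $O(N^{-2})$. So the orbits concerned agree for a number of iterates of order $N^2$. By (H2) and interpolation, the corresponding loops differ in $C^2$ by less than any power of $e^{-N}$. Thus \eqref{eq:span}, and the bounds (a) in the variable $z$, hold for $\beta$ up to a factor of two.

Let $Y$ be compactly supported in $D$, and put $(v_1,\dots,v_5)^T=X^T(XX^T)^{-1}Y$. Then $Y=\sum v_iX_i$ and $\|v_i\|_{C^2}\le e^{K_3N}\|Y\|_{C^2}$, where $K_3\ge K_2$ depends only on $K_2$. Since $G_i=\mathrm{id}+\eps X_i$ preserves area, $\Div X_i=O(\eps e^{2N})$. Taylor's formula now gives
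\[
\Div Y=\sum_i\big(dv_i\cdot X_i+v_i\Div X_i\big)=\sum_i\frac{v_i\circ G_i-v_i}{\eps}+O\big(\eps e^{(K_3+2)N}\|Y\|_{C^2}\big).
\]
Now choose $K\ge\max(K_1,K_3+4)$ and set $u_i=v_i/\eps$. Finitely many of the resulting discs $D$ cover $A'$, and a partition of unity gives (i).

The differential of $H|A$ is bounded below. By \eqref{eq:span}, $|dH\cdot X_i(z)|\ge ce^{-K_2N}$ for some $i$. Since
\[
H(G_i^{\pm1}z)-H(z)=\pm\eps\,dH\cdot X_i(z)+O(\eps^2e^{2N}),
\]
(ii) follows.
\end{proof}

\section{Transport of Energy}\label{sec:transport}

This section converts the loop identity into statements about trajectories. Fix $V$ as in Theorem~\ref{thm:loops}.

\paragraph{Two Invariant Measures.} The two theorems use the same argument with different finite $F$-invariant measures $\mu$.

In the \emph{horseshoe case}, fix a fully supported Markov measure on the subshift. Let $\mu$ be the measure on $\Lambda$ that has this transverse measure and is given by area on the leaves. It is invariant, because $F$ preserves area and acts on transversals by powers of the shift. Fix a box over a simply connected strip that crosses $A'$ from one boundary circle to the other. In it, after normalization,
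\[
\mu=\nu^-(da)\,\nu^+(db)\,\mathrm{area}_{P_{ab}}
\]
with probability measures $\nu^\pm$. In this case all functions will be supported in that box. The boxes in Proposition~\ref{prop:steer} are taken thin enough that the loops over the strip lie in it.

In the \emph{Anosov case}, $\mu$ is the volume on $H^{-1}(J)$.

Norms and inner products refer to $\mu$. Put
\[
S_n\psi=\frac1n\sum_{k=0}^{n-1}\psi\circ F^{-k}.
\]

\paragraph{Averaging along Stable Leaves.} A \emph{stable chart} is a set of fixed size partitioned into local strong stable leaves, intersected with $\Lambda$ in the horseshoe case. Let $\Es$ be the conditional expectation with respect to this partition. Then $\|\Es\psi\|_1$ is the total variation of the projection of $\psi\mu$ along the leaves.

Fix a bounded function $\sigma\ge0$ on the chart, with $\Es\sigma\ge c$, whose extension by zero is Lipschitz along stable leaves. In the horseshoe case take $\sigma=1$. In the Anosov case take a bump function along the leaves and use (H4).

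\begin{lemma}\label{lem:hopf}
Let $\psi$ be supported in a stable chart. Suppose that $B$ bounds both $|\psi|$ and the Lipschitz constant of $\psi$ along stable leaves. Then
\[
\|S_n\psi\|_1\le\|\Es\psi\|_1+CBn^{-1/2}.
\]
The same holds with unstable leaves in place of stable ones.
\end{lemma}

\begin{proof}
Put $\psi'=\psi-\sigma\,\Es\psi/\Es\sigma$. Then $\|\psi-\psi'\|_1=\|\Es\psi\|_1$ and $\Es\psi'=0$. On each leaf of the chart, $\psi'\circ F^k$ oscillates by at most $CBe^{-ck}$. Hence $|\langle\psi',\psi'\circ F^k\rangle|\le CB^2e^{-ck}$ for $k\ge0$. Summing gives $\|S_n\psi'\|_2^2\le CB^2/n$. For unstable leaves use $F^{-k}$, which has the same autocorrelations.
\end{proof}

\paragraph{Thickening a Plaque.} A plaque is $\mu$-null, so functions on it must be spread out before Lemma~\ref{lem:hopf} can be applied.

\begin{lemma}\label{lem:thick}
For $L\ge CN$ there is a positive linear map $u\mapsto[u]_L$, from compactly supported continuous functions on $A$ (on the strip, in the horseshoe case) to $L^\infty(\mu)$, with the following properties. The support of $[u]_L$ lies within $Ce^{-cL}$ of that of $u$, and
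\[
\|[u]_L\|_1\le C\|u\|_\infty,\qquad \|[u]_L\|_\infty\le e^{CL}\|u\|_\infty.
\]
For each loop $G_j$ of Theorem~\ref{thm:loops} and each $C^1$ function $u$ compactly supported in its disc,
\begin{equation}\label{eq:thick}
\big\|S_n[u\circ G_j-u]_L\big\|_1\le C\|u\|_{C^1}\big(e^{-cL}+e^{CL}n^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
We define $[u]_L$ for a function $u$ on any of the four plaques $P$ of a loop, regarding $u$ as a function of the coordinate $z$. It suffices to bound $\|S_n([u]_L-[u']_L)\|_1$ by the right side of \eqref{eq:thick} when $u$ and $u'$ correspond under one holonomy. The definitions will be symmetric in past and future, so we treat a stable holonomy.

\smallskip
\emph{The horseshoe case.} For $P=P_{ab}$, let $a_L$ and $b_L$ be the sets of pasts and futures that agree with $a$ and $b$ for $L$ symbols. Put
\[
[u]_L=u(z)\,\frac{1_{a_L\times b_L}}{\nu^-(a_L)\,\nu^+(b_L)}.
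\]
These sets have measure at least $e^{-CL}$, and their plaques are at distance at least $e^{-CL}$ from the other plaques of the box. So the supremum and the Lipschitz constant of $[u]_L$ are at most $e^{CL}\|u\|_{C^1}$.

Since holonomies preserve area, $\Es$ is simply the $\nu^-$-average over pasts along a stable leaf. By (H2), on a leaf with future in $b_L$, the average of $u$ over $a_L$ and that of $u'$ over $a'_L$ differ by $O(e^{-cL}\|u\|_{C^1})$. Hence $\|\Es([u]_L-[u']_L)\|_1\le Ce^{-cL}\|u\|_{C^1}$, and Lemma~\ref{lem:hopf} applies.

\smallskip
\emph{The Anosov case.} Take $\eta$ small compared with the hyperbolic rates and H\"older exponents, so that the factors $e^{\eta L}$ below are absorbed in $e^{-cL}$. Since $L\ge CN$, we have $F^kP\subset\{x=0\}$ for $k\ge L/2$, and $F^kP\subset\{y=0\}$ for $k\le-L/2$.

Fix a small $r_0>0$. For $\zeta_0\in P$ and $|\bar x|,|\bar y|<r_0$ there is a unique $\zeta$ with
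\begin{gather*}
z(\zeta)=z(\zeta_0),\qquad x(F^L\zeta)=\bar x,\qquad y(F^{-L}\zeta)=\bar y,\\
\operatorname{dist}(F^k\zeta,F^k\zeta_0)\le Cr_0e^{-c(L-|k|)}\qquad(|k|\le L).
\end{gather*}
Indeed, linearize along the orbit of $\zeta_0$. Solve for the stable component forward from $-L$, for the unstable component backward from $L$, and for the center component outward from $0$. If $c$ lies between $\eta$ and the hyperbolic rates, the solution operator is bounded, uniformly in $L$, for the norm $\max_k e^{c(L-|k|)}|\cdot|$. The contraction principle then gives $\zeta$.

For fixed $(\bar x,\bar y)$ these points form a surface $P(\bar x,\bar y)$. Its tangent planes are close to $E^c$, by domination. Let $\chi$ be a smooth radial probability density, compactly supported in $|\bar x|<r_0$ and positive at $0$. Define
\[
[u]_L\,\mu=\iint\chi(\bar x)\chi(\bar y)\;u\,|\omega|_{P(\bar x,\bar y)}\;d\bar x\,d\bar y .
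\]
On the tube swept out by the surfaces, this measure is $u\,\chi(x\circ F^L)\,\chi(y\circ F^{-L})$ times the absolute value of the top-degree form $\omega\wedge(F^L)^*dx\wedge(F^{-L})^*dy$. So the supremum and the Lipschitz constant of $[u]_L$ are at most $e^{CL}\|u\|_{C^1}$. The first assertions of the lemma are immediate.

Put $\pi=z\circ F^L:P\to A$. This map preserves area, and $\|D\pi^{\pm1}\|\le Ce^{\eta L}$. Lifting to the universal cover of $A$, we may regard it as an embedding. We claim that the projection of $F^L_*([u]_L\mu)$ to $\{y=0\}$ along stable leaves is
\begin{equation}\label{eq:proj}
(u\circ\pi^{-1})(z)\,\chi(x)\,\mathrm{area}(dz)\,dx+O\big(e^{-cL}\|u\|_{C^1}\big)\quad\text{in total variation.}
\end{equation}
Fix $\bar y$, and let $Z$ be the union over $\bar x$ of the surfaces $F^LP(\bar x,\bar y)$. We use three facts.

First, $|y(F^k\zeta)|\le Ce^{-cL}$ for $3L/4\le k\le L$, by \eqref{eq:nf}. At the first of these times $F^k\zeta$ is within $Ce^{-cL}$ of $F^k\zeta_0$. So \eqref{eq:nf} gives $z(F^L\zeta)=\pi(\zeta_0)+O(e^{-cL})$.

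Second, $Z$ is an open piece of $F^{2L}\{y=\bar y\}$, so its tangent spaces are within $Ce^{-cL}$ of $E^c\oplus E^u$. This bundle is H\"older and is tangent to $\{y=0\}$. Hence $Z$ is $Ce^{-cL}$-close to $\{y=0\}$ in $C^1$.

Third, on $\{y=0\}$ the form $\omega$ is the pull-back of the area by $z$. Since $F$ is symplectic, the second fact shows that $z\circ F^L$ has Jacobian $1+O(e^{-cL})$ from $|\omega|_{P(\bar x,\bar y)}$ to area.

Thus $z\circ F^L$ is a local diffeomorphism on $P(\bar x,\bar y)$, and it is exponentially close to $\pi$. By degree, each point in the image of $\operatorname{supp}u$ under either map has exactly one preimage. The function $u\circ\pi^{-1}$ has Lipschitz constant at most $Ce^{\eta L}\|u\|_{C^1}$. So the measure carried by $Z$ has the form \eqref{eq:proj} in the coordinates $(z,x)$. By (H4), the stable holonomy from $Z$ to $\{y=0\}$ moves points by $O(e^{-cL})$ and has Jacobian $1+O(e^{-cL})$. Integrating over $\bar y$ proves \eqref{eq:proj}.

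Points of two plaques that correspond under stable holonomy have the same image under $z\circ F^L$. So the main terms in \eqref{eq:proj} agree for $u$ and $u'$. Apply Lemma~\ref{lem:hopf} to $([u]_L-[u']_L)\circ F^{-L}$, in the chart formed by the stable leaves through $\{y=0\}$. Composition with $F^{-L}$ commutes with $S_n$ and preserves norms, so the bound follows.
\end{proof}

Choose $L=C_1N$ and then $n=\lceil e^{C_2N}\rceil$, with large integers $C_1$ and $C_2$. Theorem~\ref{thm:loops}(i) and Lemma~\ref{lem:thick} give
\begin{equation}\label{eq:main}
\big\|S_n[\Div Y]_L\big\|_1\le Ce^{-2N}\|Y\|_{C^2}.
\end{equation}
Recall that a compactly supported function of mean zero on a strip or an annulus is the divergence of a compactly supported vector field, with bounds on derivatives.

\paragraph{Crossing a Chaotic Range.}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Work in the horseshoe case. Choose bump functions $u_\pm\ge0$ of integral one, supported in the part of the strip interior to $A'$. Take $u_-$ supported where $H<E_--c$, and $u_+$ where $H>E_++c$. Then $u_+-u_-=\Div Y$ with $\|Y\|_{C^2}\le C$.

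The nonnegative functions $S_n[u_\pm]_L$ have integrals bounded below. By \eqref{eq:main} their difference is small, so they are both positive at some point. Hence an orbit segment of $\tilde\Phi_h$ with at most $nN\le e^{C/h}$ steps joins $\{H<E_-\}$ and $\{H>E_+\}$, in one direction or the other.

Take a shortest subsegment that does so. Its energies lie within $O(h^3)$ of $I$, so it is an orbit segment of $\Phi_h$. If it runs downward in energy, reverse it by $p\mapsto-p$.
\end{proof}

\paragraph{Leaving an Anosov Range.} We now work in the Anosov case. Let $u_0\ge0$ be a smooth function of $H$ on $A$, compactly supported in the interior of $A$, and equal to $1$ on an energy interval containing $\operatorname{supp}\beta$. Then $u_0\circ f=u_0$. The last lemma says that an almost invariant function is controlled by its values on the tube about $A$.

\begin{lemma}\label{lem:spread}
Let $0\le g\le1$ vanish outside $H^{-1}(I)$, and put $\vartheta=\|g\circ\tilde\Phi_h-g\|_1$. For all $L\ge CN$ and all $n\ge1$,
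\[
\|g\|_1\le C\langle g,[u_0]_L\rangle+C\,\mathrm{err},\qquad \mathrm{err}=e^{-cL}+e^{CL}\big(n^{-1/2}+nN\vartheta\big).
\]
\end{lemma}

\begin{proof}
Replacing $\psi$ by $\psi\circ\tilde\Phi_h^{\,l}$ changes $\langle g,\psi\rangle$ by at most $|l|\vartheta\|\psi\|_\infty$. In particular,
\begin{equation}\label{eq:pair}
|\langle g,\psi\rangle|\le\|S_n\psi\|_1+nN\vartheta\|\psi\|_\infty.
\end{equation}

In the stable chart through $\{y=0\}$, let $\psi_*$ be the product of $\sigma$ with a function constant on leaves, chosen so that $\psi_*\mu$ projects to $u_0(z)\chi(x)\,\mathrm{area}(dz)\,dx$. By (H4), $\psi_*$ is bounded, and $\psi_*\ge c$ on a fixed neighborhood $U$ of $A'$ in phase space. For $P=A$ we have $\pi=f^L$, which preserves $u_0$. So \eqref{eq:proj}, used with a partition of unity, gives
\[
\big\|\Es\big(\psi_*-[u_0]_L\circ F^{-L}\big)\big\|_1\le Ce^{-cL}.
\]
By Lemma~\ref{lem:hopf} and \eqref{eq:pair},
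\[
\int_Ug\,d\mu\le C\langle g,\psi_*\rangle\le C\langle g,[u_0]_L\rangle+C\,\mathrm{err}.
\]

Consider next the exact flow $\phi_0^t$ of $V_0$, and a point $\zeta$ of energy $E\in I'$. A volume-preserving Anosov flow on a connected manifold is transitive, so $W^u(\gamma_E)$ is dense in the level. It therefore meets the local strong stable leaf of $\zeta$ at some point $\zeta'$, and $\phi_0^{-t}\zeta'\in U$ for some $t>0$.

Choose a bump function $\psi'\ge0$ with $\psi'(\zeta')=1$, whose support is carried into $U$ by $\phi_0^{-t}$. Choose a bump function $\psi\ge0$ with $\psi(\zeta)=1$, such that every local stable leaf through its support meets $\{\psi'>\frac12\}$. These properties persist for admissible data, with $\tilde\Phi_h^{-\lfloor t/h\rfloor}$ in place of $\phi_0^{-t}$. By (H4), $\Es\psi\le C\,\Es\psi'$.

Put $\psi''=\psi'\,\Es\psi/\Es\psi'$, with $0/0=0$. Then $\psi''\le C\psi'$ and $\Es(\psi-\psi'')=0$. By Lemma~\ref{lem:hopf} and \eqref{eq:pair},
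\[
\langle g,\psi\rangle\le C\langle g,\psi'\rangle+C\,\mathrm{err}\le C\int_Ug\,d\mu+C\,\mathrm{err}.
\]
Finitely many of the sets $\{\psi>\frac12\}$ cover the levels of $V_0$ with energy in $I'$, and hence cover $H^{-1}(I)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The exit time $T_h$ is the same for $\Phi_h$ and $\tilde\Phi_h$. Given $k$, put $g=\min(T_h,k)/k$. This function vanishes outside $H^{-1}(I)$, and $g\circ\tilde\Phi_h-g\ge-1/k$. The left side has integral zero, so $\vartheta\le C/k$.

Choose a function of mean zero, supported in the interior of $A'$ and equal to $1$ on a fixed neighborhood of $A\cap H^{-1}(I)$. Write it as $\Div Y$ with $\|Y\|_{C^2}\le C$. The support of $[u_0-\Div Y]_L$ misses $H^{-1}(I)$. With $L$ and $n$ as in \eqref{eq:main}, inequality \eqref{eq:pair} gives
\[
\langle g,[u_0]_L\rangle=\langle g,[\Div Y]_L\rangle\le Ce^{-2N}+Ce^{CL}nN/k.
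\]
Enlarge $C_1$ and $C_2$ if necessary, and take $k=\lceil e^{C_3N}\rceil$ with $C_3$ large. Then Lemma~\ref{lem:spread} yields
\[
\operatorname{vol}\{T_h\ge k\}\le\|g\|_1\le Ce^{-2N}\le e^{-1/h}.
\]

It remains to prove that $T_h$ is finite almost everywhere. Keep $h$ fixed, and let $g$ be the indicator function of $\{T_h=\infty\}$. Then $g\circ\tilde\Phi_h\ge g$, so $\vartheta=0$. The functionals $u\mapsto\langle g,[u]_L\rangle$ are positive measures on $A$ of bounded mass. Let $\mathsf m$ be a weak limit along a sequence $L\to\infty$. It is supported in $A\cap H^{-1}(I)$.

In \eqref{eq:thick} and \eqref{eq:pair}, let $n\to\infty$ and then $L\to\infty$. This shows that $\mathsf m$ is invariant under each $G_j$ on its disc. If $\mathsf m\ne0$, then $H$ attains a maximum on $\operatorname{supp}\mathsf m$, which contradicts Theorem~\ref{thm:loops}(ii). So $\mathsf m=0$. The same limits in Lemma~\ref{lem:spread} give $\|g\|_1=0$.
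\end{proof}

\section{Conclusion}

For almost every analytic potential with a transverse homoclinic orbit on a regular energy level, the St\"ormer-Verlet method conserves energy uniformly for $e^{c/h}$ steps and fails to do so for $e^{C/h}$ steps. This holds for every small step size, both for the classical method and for its HP generalization to compact Lie groups. In an Anosov range the failure affects almost every trajectory. Thus the guarantee supplied by backward error analysis is optimal, up to the constant in the exponent.

Three questions are not settled here:
\begin{itemize}
\item whether $h\log T_h$ has a limit, which would identify the constants $c$ and $C$;
\item whether a given individual system, such as the underwater vehicle of \cite{BM}, exhibits the drift;
\item whether drift occurs for a proportion of initial data bounded below as $h\to0$, when the exact flow is chaotic but not Anosov.
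\end{itemize}

\end{document}
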